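\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\newcommand{\CC}{\mathbf{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Restrictions of characters of the symmetric group]{Restrictions of characters of the symmetric group to arbitrary subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $H$ be a subgroup of $S_n$ that involves no alternating group of degree larger than
  $w$. We show that every irreducible character of $S_n$ whose Young diagram has at most
  $cn/w$ rows and columns contains every irreducible character of $H$. We also give a
  criterion for a plethysm coefficient to be nonzero, together with a convergent expansion for its
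  logarithm. Both results are sharp up to an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The irreducible characters $\chi^\lambda$ of $S_n$ are indexed by the partitions $\lambda$
of $n$, and one may ask how their values behave when $\lambda$ is typical. Peluse and
Soundararajan~\cite{PS23} proved Miller's conjecture that almost all of these values are
divisible by any fixed integer, and they singled out the frequency of zeros as the most
interesting question left open. Miller and Scheinerman~\cite{MS} predict that this frequency is
asymptotic to $2/\log n$, which is the frequency of the zeros explained by cores~\cite{PS26}.

The value $\chi^\lambda(g)$ is determined by the multiplicities with which the
characters of the group $\langle g\rangle$ occur in $\chi^\lambda$. In this
paper we study the problem of zeros for these multiplicities, and we allow an arbitrary subgroup. For
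$H\le S_n$ and an irreducible character $\psi$ of $H$, put
\[
  m(\lambda,\psi)=\frac1{|H|}\sum_{h\in H}\chi^\lambda(h)\overline{\psi(h)}.
\]
Whether $m(\lambda,\psi)$ vanishes has been studied one family of subgroups at a time.
Swanson~\cite{Swanson} settled the group generated by an $n$-cycle. Giannelli and
Law~\cite{GL} and Law and Okitani~\cite{LO} treated linear characters of Sylow subgroups.
For $H=S_b\wr S_a$ the multiplicities include the plethysm coefficients
$\langle s_\mu[s_\nu],s_\lambda\rangle$. Deciding whether these vanish is NP-hard~\cite{FI},
and positivity has been established for special shapes, such as even partitions~\cite{BCI},
partitions with a very long first row~\cite{BIP}, and extreme constituents~\cite{PW}.

We give a condition on the shape of $\lambda$ that rules out zeros for every $H$ and every $\psi$. Write
$f^\lambda=\chi^\lambda(1)$, and let $r(\lambda)$ be the larger of the number of rows and the
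number of columns of $\lambda$.

\begin{theorem}\label{thm:main}
  There is an absolute constant $C$ with the following property. Let $n\ge3$ and $H\le S_n$, and
  let $\kappa$ be any one of the following numbers:
  \begin{enumerate}[\rm(i)]
  \item $\kappa=w$, where $w\ge4$ and no $A_k$ with $k>w$ is a quotient of a subgroup of $H$;
  \item $\kappa=|H|^{1/n}$, if $H$ is an iterated wreath product of primitive groups;
  \item $\kappa=|H|^{1/n}\log n$, if $H$ is transitive.
  \end{enumerate}
  Let $\lambda$ be a partition of $n$ with $\theta:=C\kappa\, r(\lambda)/n\le 1/2$. Then
  $\chi^\lambda|_H$ contains the regular character of $H$, and for every irreducible character
  $\psi$ of $H$,
  \begin{equation}\label{eq:main}
    (1-\theta)^n\,\frac{f^\lambda\psi(1)}{|H|}\le m(\lambda,\psi)\le(1+\theta)^n\,\frac{f^\lambda\psi(1)}{|H|}.
  \end{equation}
\end{theorem}

Case (i) with $w=4$ covers all solvable groups, and case (ii) covers all transitive maximal
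subgroups. To see how sharp the theorem is, let $\lambda$ be a rectangle with $d\le\sqrt n$ rows, so that the hypothesis reads
$d\ge 2C\kappa$. If $d<w$, then the sign character of $S_w$ does not occur in $\chi^\lambda$. If
$d<|H|^{1/n}$, then $f^\lambda\le d^n<|H|$, which leaves no room for the regular character. Thus
(i) and (ii) are optimal apart from the value of $C$, and (iii) is optimal apart from the factor $\log n$.

For plethysm coefficients we can take the shapes of $\mu$ and $\nu$ into account. Let $|h|$ denote
$n$ minus the number of cycles of $h\in S_n$.

\begin{theorem}\label{thm:plethysm}
  There is an absolute constant $C$ with the following property. Let $\mu$, $\nu$ and $\lambda$
  be partitions of $a$, $b$ and $n=ab$, and suppose that
  \[
    \theta:=C\,r(\mu)^{1/b}\,r(\nu)\,r(\lambda)/n<1.
  \]
  Then $\langle s_\mu[s_\nu],s_\lambda\rangle$ is positive, and
  \[
    \langle s_\mu[s_\nu],s_\lambda\rangle=\frac{f^\lambda f^\mu (f^\nu)^a}{a!\,b!^a}\exp\Big(\sum_{j\ge1}c_j\Big),
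    \qquad |c_j|\le \frac{n\theta^j}{j}.
  \]
  Here $c_j$ is the coefficient of $v^j$ in the logarithm of
  $\sum_{h\in S_b\wr S_a}\chi^\lambda(h)\psi(h)v^{|h|}$, where $\psi$ is the irreducible character of
  $S_b\wr S_a$ corresponding to $s_\mu[s_\nu]$.
\end{theorem}

The number $c_j$ involves only permutations with $|h|\le j$, so a bounded number of terms gives an asymptotic
formula whenever $\theta\le n^{-\delta}$ for a fixed $\delta>0$. The hypothesis is again sharp. Given $d\ge b\ge2$, let $a$ be the least
multiple of $d$ exceeding $\binom{d+b-1}{b}$. Take $\mu=(1^a)$ and $\nu=(b)$, and let $\lambda$ be
a rectangle with $d$ rows. Then $r(\mu)^{1/b}r(\nu)r(\lambda)\le8n$, and the coefficient vanishes because
$\bigwedge^a\Sym^b\CC^d=0$.

The two theorems show that zeros are rare under the uniform measure on partitions.

\begin{corollary}\label{cor:almostall}
  There is an absolute constant $c>0$ such that, for all but $o(p(n))$ partitions $\lambda$ of $n$, the
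  character $\chi^\lambda$ contains the regular character of every subgroup that involves no
  $A_k$ with $k>c\sqrt n/\log n$, and of every transitive subgroup of order at most
  $(c\sqrt n/\log^2n)^n$. Further, if $n=ab\to\infty$ with $b\ge2$ and $a\ge(\log n)^{11}$, then the proportion of
  triples $(\lambda,\mu,\nu)$ with $\langle s_\mu[s_\nu],s_\lambda\rangle=0$ tends to $0$.
\end{corollary}

We also record an application to invariant theory. B\"urgisser and Ikenmeyer~\cite{BI} studied
the least degree of a nonconstant $\mathrm{SL}_d$-invariant of forms of degree $b$ in $d$
variables. This degree is $d$ when $b$ is even. For odd $b$ we obtain its order of magnitude.

\begin{corollary}\label{cor:invariants}
  Let $b\ge3$ be odd and let $d$ be large in terms of $b$. The least degree of a nonconstant
  $\mathrm{SL}_d$-invariant polynomial on $\Sym^b\CC^d$ lies between two positive absolute constants
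  times $d^{\,b/(b-1)}$.
\end{corollary}

Three earlier results are close in spirit. Duyan, Halasi and Mar\'oti~\cite{DHM} showed that a
transitive group has a regular orbit on colorings with $d$ colors once $d\ge48|H|^{1/n}$. This is an analogue
of Theorem~\ref{thm:main} for the reducible module $(\CC^d)^{\otimes n}$. Kempe, Pyber and
Shalev~\cite{KPS} estimated character sums, on average over $\lambda$, for subgroups of large minimal degree.
Slonim~\cite{Slonim} proved an asymptotic formula for the Kronecker coefficients of characters of
nearly maximal degree. There are also strong pointwise bounds for characters, due to F\'eray and \'Sniady~\cite{FS} and
Teyssier~\cite{Teyssier}, but these cannot give our results through the triangle inequality. For example, let $H$ be
generated by $n/2$ disjoint transpositions, let $\psi$ be trivial, and let $\lambda$ be a rectangle with twice as many rows
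as columns. Then the transpositions make a negative contribution to $m(\lambda,\psi)$ that exceeds the contribution
of the identity by a factor of order $\sqrt n$.

Our results do not determine the proportion of zeros in the character table itself. When $H=\langle g\rangle$, the value
$\chi^\lambda(g)$ measures the small differences between the multiplicities, and we obtain no
lower bound for those differences. We also do not know whether the factor $\log n$ in (iii) can be removed.

\section{Proof outline}\label{sec:outline}

We regard a symmetric function $F=\sum_\rho F_\rho p_\rho$, homogeneous of degree $n$, as a polynomial in the
power sums $p_1,p_2,\dots$. For $R>0$ put
\[
  \Omega(R)=\{(p_1,p_2,\dots):\ p_1=1\text{ and }|p_k|\le R^{1-k}\text{ for all }k\ge2\},
\]
and call $F$ \emph{$R$-stable} if it has no zero in $\Omega(R)$. This property persists when $R$
increases, and it is preserved by products. To a character $\psi$ of $H\le S_n$ we attach
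\[
  F_\psi=\frac1{|H|}\sum_{h\in H}\psi(h)\,p_{\rho(h)},
\]
where $\rho(h)$ is the cycle type of $h$. This is the Frobenius characteristic of the character of $S_n$ induced
from $\psi$, so that $m(\lambda,\psi)=\langle s_\lambda,F_\psi\rangle$. We will show that both sides of this
pairing are stable, and that the pairing of two sufficiently stable functions cannot vanish.
Obtaining an expansion from a zero-free region in this way is a standard device in statistical mechanics
(see~\cite{Barvinok}).

\begin{proposition}\label{prop:schur}
  There is an absolute constant $C_0\ge1$ such that every Schur function $s_\lambda$ is $C_0r(\lambda)$-stable.
\end{proposition}

As usual, put $z_\rho=\prod_kk^{m_k}m_k!$ when $\rho$ has $m_k$ parts equal to $k$, and let $\ell(\rho)=\sum_km_k$.

\begin{proposition}\label{prop:pairing}
  Let $F$ and $G$ be homogeneous of degree $n$. If $F$ is $R$-stable and $G$ is $R'$-stable, then
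  \[
    \sum_{\rho}z_\rho F_\rho G_\rho\,v^{\,n-\ell(\rho)}\ne0\qquad\text{for }|v|\le\frac{n}{200RR'}.
  \]
\end{proposition}

For a general subgroup, $F_\psi$ need not be stable in a useful range. For instance, let $H$ consist of the even elements in the
group generated by $n/2$ disjoint transpositions. If $\psi$ is trivial, then $F_\psi$ is proportional to
$(p_1^2+p_2)^{n/2}+(p_1^2-p_2)^{n/2}$, which has zeros with $p_1=1$ and $|p_2|\ll1/n$. We get around this by
enlarging $H$.

Fix a large absolute constant $A$, as required in Section~\ref{sec:groups}. Call a permutation group \emph{thin} if,
for every $u$, at most $A^u$ of its elements move exactly $u$ points. A \emph{tower} is an iterated wreath product
$L_1\wr L_2\wr\dots\wr L_j$ in its imprimitive action, with $L_1$ acting on the smallest blocks, in which each $L_i$
has degree at least $2$ and is either a full symmetric group or thin. The trivial group of degree $1$ is the
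tower with $j=0$.

\begin{proposition}\label{prop:wreath}
  There is an absolute constant $C_1$ for which the following hold.
  \begin{enumerate}[\rm(a)]
  \item If $\nu$ is a partition of $b$, then $s_\mu[s_\nu]$ is $C_1r(\mu)^{1/b}r(\nu)$-stable.
  \item If $\psi$ is an irreducible character of a tower $W$ of degree $n$, then $F_\psi$ is $C_1|W|^{1/n}$-stable.
  \end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:embed}
  There is an absolute constant $C_2$ such that, if $H$ and $\kappa$ are as in Theorem~\ref{thm:main}, then $H$ is contained in
  a direct product of towers $W_i$, acting on disjoint sets of sizes $n_i$, with $|W_i|^{1/n_i}\le C_2\kappa$ for every $i$.
\end{proposition}

The results of the introduction follow quickly from these four propositions.

\begin{proof}[Deducing Theorems~\ref{thm:main} and~\ref{thm:plethysm}]
  Let $\psi$ be a character of a group $W\le S_n$, and suppose that $F_\psi$ is $R$-stable. Apply
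  Proposition~\ref{prop:pairing} to $s_\lambda$ and $F_\psi$. The resulting polynomial in $v$ has degree less than $n$, and
  so by Proposition~\ref{prop:schur} it factors as
  \begin{equation}\label{eq:factor}
    \frac1{|W|}\sum_{h\in W}\chi^\lambda(h)\psi(h)v^{|h|}=\frac{f^\lambda\psi(1)}{|W|}\prod_{i=1}^n(1+\zeta_iv),
    \qquad|\zeta_i|\le\frac{200C_0\,r(\lambda)R}{n}.
  \end{equation}
  At $v=1$ the left side is the nonnegative integer $m(\lambda,\psi)$.

  For Theorem~\ref{thm:plethysm} take $W=S_b\wr S_a$ and $F_\psi=s_\mu[s_\nu]$, so that
  $\psi(1)=f^\mu(f^\nu)^a$. Proposition~\ref{prop:wreath}(a) gives $|\zeta_i|\le\theta$ if $C\ge200C_0C_1$. The theorem
  follows, with $c_j=(-1)^{j-1}\sum_i\zeta_i^j/j$.

  For Theorem~\ref{thm:main} let $W=\prod_iW_i$ be the group given by Proposition~\ref{prop:embed}. If $\xi$ is an irreducible character
  of $W$, then $F_\xi$ is a product of functions covered by Proposition~\ref{prop:wreath}(b), so it is
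  $C_1C_2\kappa$-stable. If $C\ge200C_0C_1C_2$, then~\eqref{eq:factor} proves~\eqref{eq:main} for $W$ and $\xi$. For an irreducible character $\psi$ of $H$ we have
  \[
    m(\lambda,\psi)=\sum_\xi m(\lambda,\xi)\langle\xi|_H,\psi\rangle
    \qquad\text{and}\qquad
    \sum_\xi\xi(1)\langle\xi|_H,\psi\rangle=\frac{|W|}{|H|}\psi(1),
  \]
  and so~\eqref{eq:main} passes from $W$ to $H$. Finally, $|H|\le(C_2\kappa)^n$, while the hook length formula gives
  $f^\lambda\ge n!/(2r(\lambda))^n\ge(C\kappa/e)^n$. Hence $m(\lambda,\psi)\ge\psi(1)$ once $C\ge2eC_2$.
\end{proof}

\begin{proof}[Deducing Corollaries~\ref{cor:almostall} and~\ref{cor:invariants}]
  By a theorem of Erd\H os and Lehner~\cite{EL}, almost all partitions of $n$ satisfy
  $r(\lambda)\le\sqrt n\log n$. Together with Theorem~\ref{thm:main}, this gives the first assertion of
  Corollary~\ref{cor:almostall}. Likewise, almost all $\mu$ and $\nu$ satisfy $r(\mu)\le\sqrt a\log n$ and
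  $r(\nu)\le\sqrt b\log n$; these bounds are trivial when $a$ or $b$ is at most $\log^2n$. In
  Theorem~\ref{thm:plethysm} we then have $\theta\ll a^{-1/4}(\log n)^{5/2}=o(1)$, which gives the second assertion.

  The dimension of the space of invariants of degree $a$ is the coefficient of $s_{(k^d)}$ in $s_{(a)}[s_{(b)}]$, where
  $kd=ab$. For odd $b$, the involution $\omega$ shows that this is also the coefficient of $s_{(d^k)}$ in
  $s_{(1^a)}[s_{(1^b)}]$. If it is nonzero, then $\bigwedge^a\bigwedge^b\CC^k\ne0$, so $a\le\binom kb$. This gives
  $k^{b-1}\ge(b-1)!\,d$, and therefore $a\gg d^{\,b/(b-1)}$. In the other direction, take $k=bj$ and $a=jd$ with
  $j=\lceil C^2d^{1/(b-1)}\rceil$, where $C>1$ is as in Theorem~\ref{thm:plethysm}. For large $d$ we have $k\le d$, and then
  $\theta=C(jd)^{1/b}/j<1$.
\end{proof}

Proposition~\ref{prop:pairing} is proved in Section~\ref{sec:pairing}, and Proposition~\ref{prop:schur} in
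Section~\ref{sec:schur}. Sections~\ref{sec:wreath} and~\ref{sec:groups} contain the proofs of
Propositions~\ref{prop:wreath} and~\ref{prop:embed}.

\section{Proof of Proposition~\ref{prop:pairing}}\label{sec:pairing}

We need the following form of the Schur--Szeg\H o composition theorem. Its proof uses the contraction method of Asano~\cite{Asano}.

\begin{lemma}\label{lem:compose}
  Suppose that $P(x,y)=\sum_{0\le i,j\le n}P_{ij}x^iy^j$ has no zero with $|x|\le\delta$ and $|y|\le\delta'$. Then
  $\sum_iP_{ii}\binom ni^{-1}u^i\ne0$ for $|u|\le\delta\delta'$.
\end{lemma}

\begin{proof}
  Replace $x^i$ by $e_i(x_1,\dots,x_n)/\binom ni$ and $y^j$ by $e_j(y_1,\dots,y_n)/\binom nj$, where $e_i$ is the elementary
  symmetric polynomial. The Grace--Walsh--Szeg\H o theorem~\cite[Section~3.4]{RS} states that any value taken by a
  symmetric multiaffine polynomial at points of a closed disc is also taken when all the variables equal a single point of that disc.
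  Applying it to the $x_i$ and then to the $y_i$, we see that the new polynomial has no zero with all $|x_i|\le\delta$ and $|y_i|\le\delta'$.

  Now suppose that $\alpha+\beta x+\beta'y+\gamma xy$ has no zero with $|x|\le\delta$ and $|y|\le\delta'$. Putting $x=\delta t$
  and $y=\delta't$ gives a polynomial in $t$ with no zero in the closed unit disc, so $|\gamma|\delta\delta'<|\alpha|$. Thus
  $\alpha+\gamma u\ne0$ for $|u|\le\delta\delta'$. Apply this to each pair $(x_i,y_i)$ in turn. We find that
  $\sum_iP_{ii}\binom ni^{-2}e_i(u_1,\dots,u_n)\ne0$ when all $|u_i|\le\delta\delta'$, and it remains to set $u_i=u$.
\end{proof}

In particular, let $\sum_{i\le n}a_ix^i$ have no zero in $|x|\le\delta$, and let $\sum_{i\le n}\binom ni\gamma_iy^i$ have no zero in
$|y|\le\delta'$. Then $\sum_ia_i\gamma_iu^i$ has no zero in $|u|\le\delta\delta'$. We use two sequences of multipliers $\gamma_i$.

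First, take $\gamma_i=n!/(n-i)!$. Then $\sum_i\binom ni\gamma_iy^i=n!\,y^nL_n(-1/y)$, where $L_n$ is the Laguerre polynomial. The zeros
of $L_n$ are the eigenvalues of the symmetric tridiagonal matrix with diagonal $1,3,\dots,2n-1$ and off-diagonal $1,\dots,n-1$, so
they have modulus less than $4n$. We may therefore take $\delta'=1/(4n)$. It follows that, under the hypothesis of Lemma~\ref{lem:compose},
\begin{equation}\label{eq:fischer}
  \sum_ii!\,P_{ii}u^i\ne0\qquad\text{for }|u|\le\frac{\delta\delta'}{4n}.
\end{equation}
Second, take $\gamma_i=n^i(n-i)!/n!$. Then $\sum_i\binom ni\gamma_iy^i=\sum_{i\le n}(ny)^i/i!$. For $|y|\le1/5$ this differs from
$e^{ny}$ by at most $\sum_{i>n}(e/5)^i<e^{-n/5}$, so we may take $\delta'=1/5$.

Now consider $F(1,x_2,\dots,x_n)\,G(1,y_2,\dots,y_n)$, and apply~\eqref{eq:fischer} to each pair $(x_k,y_k)$ in turn. This shows that
\[
  \sum_\rho F_\rho G_\rho\prod_{k\ge2}m_k!\,u_k^{m_k}\ne0\qquad\text{when }|u_k|\le\frac{(RR')^{1-k}}{4n}\text{ for all }k\ge2.
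\]
Let $|v|\le n/(200RR')$ and put $u_k=kv^{k-1}(x/n)^k$. Since $4k5^k\le200^{k-1}$, these values are permitted for $|x|\le5$. Hence
\[
  \sum_\rho\frac{z_\rho}{m_1!}F_\rho G_\rho\,v^{\,n-\ell(\rho)}\Big(\frac xn\Big)^{n-m_1}
\]
is a polynomial in $x$ of degree at most $n$ with no zero in $|x|\le5$. Apply the second sequence of multipliers, with $i=n-m_1$, and
evaluate at $1$. The result is $1/n!$ times the sum in Proposition~\ref{prop:pairing}, which is therefore nonzero.

\section{Proof of Proposition~\ref{prop:schur}}\label{sec:schur}

In this section $r=r(\lambda)$, and $C$ denotes an absolute constant that may change from line to line. We write
$(x)_d=x(x-1)\cdots(x-d+1)$.

\subsection{Reduction to the inversion of a matrix}
Let $x_i=\lambda_i+r-i$ for $1\le i\le r$. These are the positions of the beads of $\lambda$ on an abacus, and they are distinct
integers in $[0,2r)$. Put $B(x)=\prod_i(x-x_i)$. Fix complex numbers $t_2,t_3,\dots$ with $|t_k|\le r^{1-k}$, and consider the point
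\begin{equation}\label{eq:point}
  p_1=1,\qquad p_k=kt_kz^k\quad(k\ge2).
\end{equation}
We will find an absolute constant $0<\epsilon<1$ such that $s_\lambda$ is nonzero at this point when $z=\epsilon$. Every point of
$\Omega(r/\epsilon^2)$ arises in this way, so the proposition will follow with $C_0=\epsilon^{-2}$.

Write $\exp(\sum_{k\ge2}t_ku^k)=\sum_dg_du^d$. Cauchy's estimate on $|u|=r/2$ gives $|g_d|\le e^r(2/r)^d$. At the
point~\eqref{eq:point}, the complete symmetric functions are $h_k=\sum_{d\le k}g_dz^d/(k-d)!$. Define an operator $T$ on polynomials by
$(TP)(x)=xP(x-1)$, and put $G=\sum_dg_dz^dT^d$. Since $T^d(x)_j=(x)_{j+d}$, the value of $G(x)_j$ at $x_i$ is $x_i!\,h_{x_i-j}$.

Let $\mathcal P$ be the space of polynomials of degree less than $r$, and let $M(z)$ be the map on $\mathcal P$ that sends $P$ to the
remainder of $GP$ modulo $B$. By the Jacobi--Trudi formula, $s_\lambda$ is nonzero at~\eqref{eq:point} precisely when $M(z)$ is
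invertible. As $B$ divides $(x)_d$ for $d\ge2r$, we may write $M(z)=\sum_{d<2r}M_dz^d$, with $M_0=I$. Let $\sum_dN_dz^d$ be the inverse of
$M(z)$ as a formal power series. Give $\mathcal P$ the norm $\|\sum_kP_kx^k\|=\sum_k|P_k|(8r)^k$.

\begin{lemma}\label{lem:inverse}
  In the operator norm, $\|M_d\|\le C^r$ for all $d$, and $\|N_d\|\le C^r$ for $d\le r$.
\end{lemma}

\begin{proof}[Deducing Proposition~\ref{prop:schur}]
  The polynomial $M(z)\sum_{d\le r}N_dz^d-I$ has no terms of degree at most $r$. At $z=\epsilon$ its norm is therefore at most
  $2r(r+1)C^{2r}\epsilon^{r+1}$. For a small absolute constant $\epsilon$ this is less than $1$ for every $r\ge1$, and so $M(\epsilon)$ is invertible.
\end{proof}

To bound the $N_d$ we will split $B^{-1}GB$ into two triangular factors. The splitting is the dressing construction from the theory of the
Toda hierarchy~\cite{UT}, and we estimate it by the method of majorants.

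\subsection{Majorants}
For a formal Laurent series $f=\sum_kf_kx^k$ in $\CC((x^{-1}))$, let $f_+$ be its polynomial part and put $f_-=f-f_+$. The norm
$\|f\|=\sum_k|f_k|(8r)^k$, which may be infinite, is submultiplicative. Define
\[
  f^*(y)=\sum_{j\ge0}\|f^{(j)}\|\frac{y^j}{j!}=\sum_{k\ge0}|f_k|(8r+y)^k+\sum_{k<0}|f_k|(8r-y)^k,
\]
and let $\preceq$ denote coefficientwise inequality between power series in $y$. The formulas of Leibniz and Taylor give, for $a\ge0$,
\begin{equation}\label{eq:rules}
  \begin{gathered}
    (fg)^*\preceq f^*g^*,\qquad(f_\pm)^*\preceq f^*,\qquad\big(f(x-a)\big)^*(y)\preceq f^*(y+a),\\
    \big(f(x-a)-f(x)\big)^*(y)\preceq a\,(f^*)'(y+a).
  \end{gathered}
\end{equation}
The majorant of $1/(x-x_i)$ is $1/(8r-y-x_i)$, which is at most $1/r$ at $y=5r$. Hence
\begin{equation}\label{eq:B}
  B^*(5r)\le(15r)^r,\qquad(1/B)^*(5r)\le r^{-r},\qquad P^*(5r)\le2^r\|P\|\quad(P\in\mathcal P).
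\end{equation}
The remainder of a polynomial $Q$ modulo $B$ is $B\cdot(Q/B)_-$, and $T^dP=(x)_dP(x-d)$. So for $d<2r$,
\[
  \|M_dP\|\le15^r|g_d|(10r)^dP^*(d)\le C^r\|P\|.
\]
This is the first assertion of Lemma~\ref{lem:inverse}.

\subsection{The factorization}
Let $(\Lambda f)(x)=f(x-1)$, so that $T=x\Lambda$. We work in the ring of formal operators $X=\sum_{k\ge0}z^kX_k\Lambda^k$ with
$X_k\in\CC((x^{-1}))$, and we define $X_\pm$ by taking these parts of each $X_k$. Put
\[
  X(0)=B^{-1}\Big(\sum_{k\ge2}t_kz^kT^k\Big)B,\qquad\text{so that}\qquad X_k(0)=t_k\,(x)_k\prod_{i=1}^r\Big(1-\frac k{x-x_i}\Big)
\]
for $k\ge2$, and $e^{X(0)}=B^{-1}GB$. Define $X(\tau)$, $U(\tau)$ and $V(\tau)$ by the differential equations
\[
  \dot X=[X_-,X_+],\qquad\dot U=-X_+U,\qquad\dot V=-VX_-,\qquad U(0)=V(0)=1.
\]
Since $X$ has no constant term in $z$, these equations can be solved uniquely, one power of $z$ at a time, and each coefficient is a polynomial in $\tau$.

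\begin{lemma}\label{lem:factor}
  At $\tau=1$ we have $U\,B^{-1}GB\,V=1$. Moreover, $U_d^*(r)\le C^r$ and $V_d^*(r)\le C^r$ for $d\le r$.
\end{lemma}

\begin{proof}
  As $\dot X=[X,X_+]$, the derivative of $U^{-1}XU$ vanishes, and so $XU=UX(0)$. Therefore $Z=Ue^{\tau X(0)}V$ satisfies
  $\dot Z=-X_+Z+XZ-ZX_-=[X_-,Z]$ and $Z(0)=1$. It follows that $Z=1$, which is the first assertion.

  Define numbers $\gamma_k$ and power series $\vartheta_k$ by
  \[
    \gamma_k=k\,40^k+\sum_{\substack{a+b=k\\a,b\ge1}}\gamma_a\gamma_b,\qquad\vartheta_k(y)=\frac{5r}{5r-k-y}.
  \]
  The generating function $\Gamma(u)=\sum_{k\ge1}\gamma_ku^k$ satisfies $\Gamma=40u(1-40u)^{-2}+\Gamma^2$. It is thus analytic at $0$, so
  $\gamma_k\le C^k$. We claim that, for $1\le k\le r$ and $0\le\tau\le1$,
  \begin{equation}\label{eq:claim}
    X_k(\tau)^*\preceq\frac{r\gamma_k}{k}\,e^{k\tau}\,\vartheta_k^{2k-1}.
  \end{equation}
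  To begin with, $X_k(0)^*(5r)\le r^{1-k}(14r)^k(1+k/r)^r\le r\,40^k$. Since $X_k(0)^*$ has nonnegative coefficients, this gives
  \[
    X_k(0)^*\preceq r\,40^k\,\vartheta_0\preceq r\,40^k\,\vartheta_k^{2k-1}.
  \]
  Now assume~\eqref{eq:claim} for all indices less than $k$. We have
  \[
    [f\Lambda^a,g\Lambda^b]=\Big(f(x)\big(g(x-a)-g(x)\big)-g(x)\big(f(x-b)-f(x)\big)\Big)\Lambda^{a+b}.
  \]
  Also $\vartheta_b'=\vartheta_b^2/(5r)$, and for $a+b=k$ we have $\vartheta_b(y+a)=\vartheta_k(y)$ and $\vartheta_a\preceq\vartheta_k$. So~\eqref{eq:rules} yields
  \begin{align*}
    (\dot X_k)^*(y)&\preceq2\sum_{a+b=k}a\,X_a^*(y)\,(X_b^*)'(y+a)\\
    &\preceq2e^{k\tau}\sum_{a+b=k}r\gamma_a\vartheta_k^{2a-1}\cdot\frac{r\gamma_b}{b}\cdot\frac{2b-1}{5r}\,\vartheta_k^{2b}
    \preceq re^{k\tau}\vartheta_k^{2k-1}\sum_{a+b=k}\gamma_a\gamma_b.
  \end{align*}
  Integrating in $\tau$ and adding the bound for $X_k(0)^*$ proves~\eqref{eq:claim}. Since $\vartheta_k(2r)\le5/2$, we conclude that
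  \begin{equation}\label{eq:Xbound}
    X_k(\tau)^*(2r)\le rC^k\qquad(k\le r,\ 0\le\tau\le1).
  \end{equation}

  Solve the equation for $U$ by iteration. For $1\le d\le r$, this expresses $U_d$ as a signed sum over the compositions $d=k_1+\dots+k_j$. The term
  for a given composition is an integral, over a simplex of volume $1/j!$, of a product of the $j$ functions $(X_{k_i})_+$, each shifted by at most $d$.
  There are fewer than $2^d$ compositions, so~\eqref{eq:rules} and~\eqref{eq:Xbound} give
  \[
    U_d^*(r)\le2^dC^d\sum_{j\ge0}\frac{r^j}{j!}\le(2Ce)^r.
  \]
  The same argument applies to $V$.
\end{proof}

\subsection{Completing the proof of Lemma~\ref{lem:inverse}}
Take $\tau=1$. The coefficients of $U$ are polynomials, so $U$ preserves $\CC[x][[z]]$. The coefficients of $V-1$ have no
polynomial part, so $V$ and $V^{-1}$ preserve the series whose polynomial part is zero.

Let $Q\in\mathcal P$ and put $P=\sum_dz^dN_dQ$. Then $B^{-1}GB(P/B)-Q/B$ lies in $\CC[x][[z]]$. Apply $U$ and use
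Lemma~\ref{lem:factor}. We find that $V^{-1}(P/B)-U(Q/B)$ also lies in $\CC[x][[z]]$. As $P/B$ has no polynomial part, it follows that
\[
  P=B\cdot V\big((U(Q/B))_-\big).
\]
Compare coefficients of $z^d$ for $d\le r$. By~\eqref{eq:rules}, \eqref{eq:B} and Lemma~\ref{lem:factor},
\[
  \|N_dQ\|\le\|B\|\sum_{a+b=d}\|V_a\|\,U_b^*(a)\,(Q/B)^*(d)\le C^r\|Q\|,
\]
as required.

\section{Wreath products: Proof of Proposition~\ref{prop:wreath}}\label{sec:wreath}

For a homogeneous symmetric function $F$ with $F(1,0,0,\dots)\ne0$, put $\widehat F=F/F(1,0,0,\dots)$. Recall that
$p_j[F]=F(p_j,p_{2j},\dots)$.

\begin{lemma}\label{lem:size}
  If $F$ has degree $k$ and is $R$-stable, then $2^{-k}\le|\widehat F|\le2^k$ on $\Omega(2R)$.
\end{lemma}

\begin{proof}
  At a point of $\Omega(2R)$, the polynomial $v\mapsto\widehat F(1,vp_2,v^2p_3,\dots)$ has degree at most $k$, constant term $1$,
  and no zero in $|v|\le2$. Factor it and put $v=1$.
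\end{proof}

\begin{lemma}\label{lem:adams}
  Suppose that $F$ has degree $k$, and that $4^{-k}\le|\widehat F|\le4^k$ on $\Omega(R)$. Then, on $\Omega(R)$ and for all $j\ge2$,
  \[
    \bigg|\frac{p_j[F]}{F^j}\bigg|\le\eta^{\,j-1},\qquad\text{where }\eta=\frac{(64/R)^k}{|F(1,0,0,\dots)|}.
  \]
\end{lemma}

\begin{proof}
  Put $q_i=R^{(j-1)i}p_{ji}$, so that $|q_i|\le R^{1-i}$ for all $i\ge1$. By homogeneity, $p_j[F]=R^{-(j-1)k}F(q_1,q_2,\dots)$. In bounding
  $|F(q_1,q_2,\dots)|$ we may assume that $|q_1|=1$, by the maximum principle, and then that $q_1=1$, by homogeneity. Thus
  $|\widehat F(q_1,q_2,\dots)|\le4^k$, and so $|p_j[\widehat F]/\widehat F^j|\le R^{-(j-1)k}4^{(j+1)k}$. The lemma follows since $j+1\le3(j-1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wreath}(a)]
  Let $R=C_1r(\mu)^{1/b}r(\nu)$ with $C_1\ge128C_0$. By Proposition~\ref{prop:schur} and Lemma~\ref{lem:size}, we may apply
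  Lemma~\ref{lem:adams} to $s_\nu$. The hook length formula gives $s_\nu(1,0,0,\dots)\ge(2r(\nu))^{-b}$, and so
  \[
    \eta\le\Big(\frac{128\,r(\nu)}{R}\Big)^b\le\frac1{C_0r(\mu)}.
  \]
  On $\Omega(R)$, put $q_j=p_j[s_\nu]/s_\nu^j$. Then $(1,q_2,q_3,\dots)$ lies in $\Omega(C_0r(\mu))$. A second application of
  Proposition~\ref{prop:schur} shows that $s_\mu[s_\nu]=s_\nu^{|\mu|}\,s_\mu(1,q_2,q_3,\dots)$ is nonzero.
\end{proof}

A tower may have as many as $\log_2n$ levels, so in part (b) we cannot afford to lose a constant factor in $R$ at each level. We
avoid this by keeping $R$ fixed and carrying two-sided bounds through the induction.

\begin{proof}[Proof of Proposition~\ref{prop:wreath}(b)]
  We show by induction on the number of levels that, if $R\ge C_1|W|^{1/n}$, then
  \begin{equation}\label{eq:induct}
    4^{1-n}\le|\widehat F_\psi|\le4^{n-1}\qquad\text{on }\Omega(R).
  \end{equation}
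  For the trivial tower $F_\psi=p_1$, and~\eqref{eq:induct} holds. Now let $W=K\wr L$, where $K$ is a tower of degree $k$, the group $L$ has
  degree $m\ge2$ and is symmetric or thin, and $n=km$. Since
  \begin{equation}\label{eq:order}
    |W|^{1/n}=|K|^{1/k}\,|L|^{1/(km)},
  \end{equation}
  the inductive hypothesis applies to $K$ with the same $R$.

  We use the standard description of the irreducible characters of a wreath product~\cite[Section~4.3]{JK}. There are irreducible
  characters $\nu_1,\dots,\nu_m$ of $K$, and an irreducible character $\phi$ of the stabilizer $I\le L$ of this $m$-tuple, such that $\psi$ is induced from
  the character
  \[
    (g_1,\dots,g_m;\sigma)\mapsto\phi(\sigma)\prod_c\nu_c(g_c)
  \]
  of $K\wr I$. Here $c$ runs over the cycles of $\sigma$, the character $\nu_c$ is the common value of $\nu_i$ on $c$, and $g_c$ is the product of the $g_i$ along $c$.
  The cycle lengths of $(g_1,\dots,g_m;\sigma)$ are those of the elements $g_c$, multiplied by the lengths $\ell(c)$ of the corresponding cycles. Averaging over $K^m$ gives
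  \[
    F_\psi=\frac1{|I|}\sum_{\sigma\in I}\phi(\sigma)\prod_cp_{\ell(c)}[F_{\nu_c}].
  \]
  On $\Omega(R)$, put $q_j(\nu)=p_j[F_\nu]/F_\nu^j$. Then
  \[
    \widehat F_\psi=Q\prod_{i=1}^m\widehat F_{\nu_i},\qquad\text{where }Q=\sum_{\sigma\in I}\frac{\phi(\sigma)}{\phi(1)}\prod_cq_{\ell(c)}(\nu_c).
  \]
  We have $F_\nu(1,0,0,\dots)\ge1/|K|$. For $C_1\ge64$, Lemma~\ref{lem:adams} and~\eqref{eq:order} therefore give
  \[
    |q_j(\nu)|\le\eta^{\,j-1},\qquad\text{where }\eta=\frac{64}{C_1}\,|L|^{-1/m}.
  \]

  Suppose first that $L=S_m$. Then $I$ is a Young subgroup, and $Q$ is a product of factors $\widehat s_\mu(1,q_2(\nu),q_3(\nu),\dots)$, where the
  sizes of the partitions $\mu$ add up to $m$. If $C_1$ is large, then $\eta\le64e/(C_1m)\le1/(2C_0m)$. Proposition~\ref{prop:schur} and
  Lemma~\ref{lem:size} now give $2^{-m}\le|Q|\le2^m$.

  Suppose instead that $L$ is thin. A permutation $\sigma$ that moves $u$ points contributes at most $\eta^{u/2}$ to $Q$. Hence
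  $|Q-1|\le\sum_{u\ge2}A^u\eta^{u/2}\le1/2$ if $C_1$ is large, and again $2^{-m}\le|Q|\le2^m$.

  In both cases $|\widehat F_\psi|$ and its reciprocal are at most $2^m4^{(k-1)m}=4^n2^{-m}\le4^{n-1}$. This proves~\eqref{eq:induct}.
\end{proof}

\section{Proof of Proposition~\ref{prop:embed}}\label{sec:groups}

We use three classical facts about a primitive group $L$ of degree $m$ that does not contain $A_m$. First, $|L|\le4^m$, by a theorem of
Praeger and Saxl~\cite{PrS}. Second, if $L$ is $2$-transitive, then each of its nonidentity elements moves $\gg m$ points; this is due to Bochert
(see~\cite[Section~5.4]{DM}). For the third, let $c(x,y)$ denote the $L$-orbit of the pair $(x,y)$, and put
\[
  D(x,x')=\{y:c(y,x)\ne c(y,x')\}.
\]
Babai~\cite{Babai} proved that, if $L$ is not $2$-transitive, then $|D(x,x')|\ge(\sqrt m-1)/2$ whenever $x\ne x'$.

\begin{lemma}\label{lem:primitive}
  If the absolute constant $A$ is large enough, then every primitive group $L$ of degree $m$ that does not contain $A_m$ is thin.
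\end{lemma}

\begin{proof}
  We may assume that $m$ is large. For $2$-transitive groups the lemma follows from the first two facts, so suppose that $L$ is not
  $2$-transitive. Then each set $D(x,x')$ with $x\ne x'$ has at least $\sqrt m/3$ points.

  Let $g\ne1$ be an element of $L$ that moves a set $S$ of $u$ points. If $y\notin S$, then $c(y,x)=c(y,gx)$ for every $x$. Hence
  \begin{equation}\label{eq:support}
    D(x,gx)\subseteq S\qquad\text{for all }x\in S,
  \end{equation}
  and in particular $u\ge\sqrt m/3$. Choose $j=\lceil9u\log m/\sqrt m\rceil$ points of $S$ independently at random. They miss a given
  set $D(x,x')\subseteq S$ with probability at most $m^{-3}$. So there is a list $Y$ of $j$ points of $S$ that meets every such set.

  We claim that the pairs $(y,gy)$ with $y\in Y$ determine $g$. Since $c(gy,x)=c(y,g^{-1}x)$, it follows from~\eqref{eq:support} that
  $x\in S$ if and only if $c(gy,x)\ne c(y,x)$ for some $y\in Y$. Thus the pairs determine $S$, and so they determine $g$ on the union of
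  $Y$ and the complement of $S$. This union meets every $D(x,x')$ with $x\ne x'$. By~\eqref{eq:support} only the identity fixes it pointwise, which proves the claim.
  The number of elements moving $u$ points is therefore at most $m^{2j}\le e^u$.
\end{proof}

We also take $A\ge e^4$. Below we use the elementary inequality
\begin{equation}\label{eq:elementary}
  m\,w^{2/m}\le3w\qquad(2\le m\le w).
\end{equation}
It holds because the left side, as a function of $m$, is largest at one of the endpoints.

\subsection{Cases (i) and (ii)}
The group $H$ is contained in the product of the groups that it induces on its orbits. Each of these is contained in an iterated wreath product
$L_1\wr\dots\wr L_j$ of primitive groups that are quotients of subgroups of $H$. Let $m_i$ be the degree of $L_i$, and replace $L_i$ by $S_{m_i}$ whenever it
contains $A_{m_i}$. By Lemma~\ref{lem:primitive} the result is a tower $W$. If its degree is $N$, then
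\[
  |W|^{1/N}=\prod_{i=1}^j|L_i|^{1/(m_1\cdots m_i)}.
\]
In case (i), the bound of Praeger and Saxl shows that $|L_i|^{1/m_i}\le\min(m_i,w)$ for every $i$. Thus
$|W|^{1/N}\le\min(m_1,w)\,w^{2/m_1}\le3w$, by~\eqref{eq:elementary}. In case (ii) we use the given decomposition of $H$. The replacements
multiply $|H|^{1/n}$ by at most $\prod_i2^{1/2^i}\le2$.

\subsection{Case (iii)}
As in~\cite{DHM}, we examine how the alternating groups acting on different blocks are linked. Put $\ell=\log n$. We may assume that $\ell\ge7$, since otherwise the
tower $S_n$ will do. Among the block systems of $H$ whose blocks have size at most $\ell$, choose one with the largest block size $s\ge1$.
Let $\overline H$ be the group induced on the set $\Delta$ of these blocks.

Suppose that $\overline H$ preserves a partition of $\Delta$ into $M$ blocks of size $k\ge2$, and that the group induced on one such block lies in a
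group $K$ that is symmetric or thin. Then $H$ lies in the tower $W=S_s\wr K\wr S_M$, with factors of degree $1$ omitted. The choice of $s$ gives $sk>\ell$, so that
$M^{1/(sk)}\le e$ and
\begin{equation}\label{eq:threelevels}
  |W|^{1/n}\le e\,s\,|K|^{1/(sk)}.
\end{equation}
If $K$ is thin, then $|K|\le(A+1)^k$, and the right side is $O(\ell)$. If $k\le\ell$, then we may take $K=S_k$, and the right side is
again $O(\ell)$, by~\eqref{eq:elementary}. In either situation we are done.

We are also done if $\overline H$ acts faithfully on the union of one or two block systems of $\Delta$ whose blocks have size greater than $\ell$. Indeed,
an element that moves $u$ points of $\Delta$ then moves at most $2u/\ell$ of these blocks. It is determined by the blocks it moves and their images, so there
are at most $n^{4u/\ell}=e^{4u}$ such elements. Thus $\overline H$ is itself thin, and~\eqref{eq:threelevels} applies with $M=1$.

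Now let $\mathcal C$ be a system of $M$ blocks of $\overline H$ whose size $k\ge2$ is as small as possible. The group induced on one of these blocks is primitive. By
Lemma~\ref{lem:primitive} and the remarks above, we may assume that it contains $A_k$, that $k>\ell$, and that the kernel $N$ of the
action of $\overline H$ on $\mathcal C$ is nontrivial. On each block, $N$ induces a nontrivial normal subgroup of $A_k$ or $S_k$. Its commutator subgroup $N'$ therefore
induces exactly $A_k$ on each block.

By Scott's lemma~\cite{Scott}, a subdirect product of nonabelian simple groups is a direct product of full diagonal subgroups. So $N'$ is a direct
product of copies of $A_k$, each acting faithfully on some of the blocks of $\mathcal C$ and trivially on the others, with each block belonging to exactly one copy.
These copies are permuted transitively by $\overline H$, and so each acts on the same number $t$ of blocks.

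If $t=1$, then $|H|\ge(k!/2)^M$. Taking $K=S_k$ in~\eqref{eq:threelevels} gives $|W|^{1/n}\le2e\ell\,|H|^{1/n}$, as required.

Finally, suppose that $t\ge2$. Since $k>6$, every automorphism of $A_k$ is induced by $S_k$. Hence the stabilizer of a point in one of the copies of
$A_k$ fixes exactly one point in each of the $t$ blocks on which that copy acts. Grouping together the points of $\Delta$ that have the same stabilizer in $N'$ gives a
second block system $\mathcal D$ of $\overline H$, with blocks of size $t$. If $t\le\ell$, we are done by~\eqref{eq:threelevels} applied to $\mathcal D$. Otherwise,
note that a block of $\mathcal C$ and a block of $\mathcal D$ share at most one point. So $\overline H$ acts faithfully on
$\mathcal C\cup\mathcal D$, where all blocks have size greater than $\ell$, and this situation was treated above. The proof of Proposition~\ref{prop:embed} is complete.

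\end{document}
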